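\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\VIC}{\mathsf{VIC}}
\newcommand{\SI}{\mathsf{SI}}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem*{ThmAB}{Theorems A$'$ and B$'$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
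\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Central stability for Torelli groups in every degree]
{Central stability for the homology of Torelli groups in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral homology of the Torelli subgroups of automorphism groups of free groups and of mapping class groups is centrally stable in every homological degree. Miller--Patzt--Wilson established this in degree two. We deduce it from a stronger statement: once finitely many terms are discarded, these homology groups form finitely generated $\FI$--modules. We also show that $H_k(\IA_n;\Z)$ is a finitely generated abelian group for $n\ge k^2+3k+12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Miller, Patzt, and Wilson \cite{MPW} recast conjectures of Church and Farb \cite[Section 6]{CF} as the question of whether the integral homology of Torelli groups is centrally stable, and they answered it for the second homology. In this paper we answer it in all homological degrees, both for free groups and for surfaces. We first fix the terminology. Homology has integer coefficients unless others are indicated.

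\subsection{Central stability}

Let $Q_n$ denote either $\GL_n(\Z)$ or $\Sp_{2n}(\Z)$. By a \emph{$Q_\bullet$--module} we mean a sequence
\[ M_0\longrightarrow M_1\longrightarrow M_2\longrightarrow\cdots \]
of $\Z[Q_n]$--modules and equivariant maps such that $1\times Q_{n-m}$ fixes the image of $M_m$ in $M_n$. These are the $\VIC(\Z)$--modules and $\SI(\Z)$--modules of Putman--Sam \cite{PS}. Let $\sigma_n\in Q_n$ exchange the last two coordinates, or the last two hyperbolic pairs. The rules $g\otimes x\mapsto g\otimes x$ and $g\otimes x\mapsto g\sigma_n\otimes x$ give a diagram
\[ \Ind_{Q_{n-2}}^{Q_n}M_{n-2}\rightrightarrows \Ind_{Q_{n-1}}^{Q_n}M_{n-1}\longrightarrow M_n. \]
The module $M$ has \emph{central stability degree} $\le d$ if this is a coequalizer for all $n>d$, and it is \emph{centrally stable} if such a $d$ exists. The notion originates with Putman \cite{Pu}; we use the version in \cite{MPW}.

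Permutation matrices make every $Q_\bullet$--module an $\FI$--module. We call $M$ \emph{eventually finite} if, for some $d$, replacing $M_n$ by $0$ for $n<d$ yields a finitely generated $\FI$--module. This condition implies central stability (Proposition \ref{finitecentral}), and it is the condition that we will verify.

\subsection{Central stability for Torelli groups}

\subsubsection*{Automorphisms of free groups}
Let $\IA_n$ be the kernel of $\Aut(F_n)\to\GL_n(\Z)$. Day and Putman \cite[Theorem B]{DP} showed that for $n\ge 6$ the image of $H_2(\IA_6)$ generates $H_2(\IA_n)$ over $\GL_n(\Z)$. Miller, Patzt, and Wilson \cite[Theorem A]{MPW} bounded the central stability degree of $H_2(\IA_n)$ by $38$, and Bahran \cite{Bah} lowered the bound to $9$. We know of no such result for $H_k$ with $k\ge3$, even rationally.

\begin{atheorem}\label{thmA}
For every $k\ge0$, the sequence of $\GL_n(\Z)$--representations $H_k(\IA_n)$ is centrally stable. Moreover, it is eventually finite.
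\end{atheorem}

\subsubsection*{Mapping class groups}
Let $\Mod_g$ be the mapping class group of the oriented surface $\Sigma_{g,1}$ of genus $g$ with one boundary component, and let $\cI_g$ be the kernel of $\Mod_g\to\Sp_{2g}(\Z)$. The central stability degree of $H_2(\cI_g)$ is at most $69$ by \cite[Theorem B]{MPW} and at most $9$ by Bahran \cite{Bah}. Recently Gaifullin \cite{Gai}, extending work of Minahan and Putman \cite{MP} on $H_2(\cI_g;\Q)$, proved that $H_k(\cI_g)$ is a finitely generated abelian group for $g\ge k+2$. He also proved uniform representation stability for the rational homology $H_k(\cI_g;\Q)$. Our second theorem gives stability over the integers.

\begin{atheorem}\label{thmB}
For every $k\ge0$, the sequence of $\Sp_{2g}(\Z)$--representations $H_k(\cI_g)$ is centrally stable. Moreover, it is eventually finite.
\end{atheorem}

It follows, for instance, that the $k$th Betti number of $\cI_g$ over any field is eventually a polynomial in $g$. It also follows that a single positive integer annihilates the torsion of $H_k(\cI_g)$ for all large $g$.

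\subsubsection*{Finite generation for $\IA_n$}
Theorem \ref{thmA} implies that $H_k(\IA_n)$ is finitely generated for large $n$. To our knowledge this was open even for $H_2(\IA_n;\Q)$. It fails for $H_2(\IA_3)$ by Bestvina--Bux--Margalit \cite{BBM}. For this consequence we can give an explicit range.

\begin{atheorem}\label{thmC}
Suppose that $n\ge k^2+3k+12$, or that $k=2$ and $n\ge13$. Then $H_k(\IA_n)$ is a finitely generated abelian group, and $H_k(\IA_n;\Q)$ is an algebraic representation of $\GL_n(\Z)$.
\end{atheorem}

Habiro and Katada \cite{HK} conjectured a description of the stable rational cohomology of $\IA_n$. Lindell \cite[Theorem A]{Lin} proved that this description is correct for the algebraic part of the cohomology, provided that the cohomology in lower degrees is stably finite dimensional. Theorem \ref{thmC} supplies this hypothesis and shows that the algebraic part is everything.

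\begin{acorollary}
Let $H=H_1(F_n;\Q)$. In any bounded range of degrees and for all large $n$,
\[ H^*(\IA_n;\Q)\cong \textstyle\bigwedge^*\big(\bigwedge^2H^\vee\otimes H\big)/\mathsf{IH}\ \otimes\ \Q[y_4,y_8,\dots], \]
where $|y_{4i}|=4i$ and $\mathsf{IH}$ is the quadratic ideal of \cite[Conjecture 1.1]{Lin}.
\end{acorollary}

\begin{remark}
The argument of \cite{MPW} shows that $H_k$ is centrally stable when the lower homology groups have finite polynomial degree. It stops at $k=2$ because central stability does not imply polynomiality. We supply the missing step by showing that certain unipotent subgroups of infinite rank act nilpotently on each stable homology class.

Two ideas are taken from Gaifullin \cite{Gai}: commuting twists on a highly connected complex force unipotence, and unipotence together with bounded generation forces finiteness. We do not use his theorems. Unipotence of single transvections would not suffice for polynomiality, as the permutation module $\mathbb F_p[(\Z/p)^n]$ shows.
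\end{remark}

\begin{remark}
Theorems \ref{thmA} and \ref{thmB} are not effective. We obtain no numerical bound on the central stability degree, and in particular we do not improve Bahran's bounds for $k=2$. We expect linear bounds in all three theorems, but we have not proved them.
\end{remark}

\subsection{Outline}
Section \ref{secrel} uses highly connected complexes to produce relations among the translates of a homology class. Section \ref{secmod} is algebraic and gives a criterion for a $Q_\bullet$--module to be eventually finite. Section \ref{secapp} combines the two to prove Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC}.

\section{Relations from highly connected complexes}\label{secrel}

Section \ref{subcomm} describes a general way to annihilate a homology class. We apply it twice to free groups in Section \ref{subfree} and once to surfaces in Section \ref{subsurf}. Throughout the paper, a homology class and its images under stabilization share the same name.

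\subsection{Commuting families}\label{subcomm}

A $\Gamma$--complex $X$ \emph{carries} a class $z\in H_k(\Gamma)$ if $z$ lies in the image of the equivariant homology $H_k^\Gamma(X)$. A $(k-1)$--acyclic complex carries every such class. If $X$ carries $z$, then so does the target of any equivariant map out of $X$. If $X$ is simplicial and carries $z$, then so does the full subcomplex on some finite set of vertex orbits.

\begin{definition}
Let $1\to N\to G\to Q\to1$ be exact, let $\Gamma\le N$, and let $X$ be a simplicial $\Gamma$--complex. Let $t_1,\dots,t_q\in Q$ commute pairwise. A \emph{commuting family over $t_1,\dots,t_q$} assigns to each vertex $v$ a label $\ell(v)\in\{1,\dots,q\}$ and a lift $\tau(v)\in G$ of $t_{\ell(v)}$, such that:
\begin{enumerate}
\item $\ell(\gamma v)=\ell(v)$ and $\tau(\gamma v)=\gamma\tau(v)\gamma^{-1}$ for $\gamma\in\Gamma$;
\item if $v$ and $w$ span an edge, then $\ell(v)\ne\ell(w)$ and $\tau(v)$ commutes with $\tau(w)$.
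\end{enumerate}
\end{definition}

The next proof uses the union of tori familiar from Bestvina--Brady \cite{BB}.

\begin{lemma}\label{commuting}
If $X$ carries $z\in H_k(\Gamma)$ and admits a commuting family over $t_1,\dots,t_q$, then
\[ (t_1-1)\cdots(t_q-1)\,z=0\quad\text{in }H_k(N). \]
\end{lemma}

\begin{proof}
Let $Y$ be the complex with one vertex, one circle for each vertex of $X$, and one torus $(S^1)^\sigma$ for each simplex $\sigma$. Its fundamental group is the right-angled Artin group on the $1$--skeleton of $X$. Thus $\tau$ defines a homomorphism $\pi_1(Y)\rtimes\Gamma\to G$, and hence a map from the Borel construction $Y_{h\Gamma}$ to $BG$.

The labels define a $\Gamma$--invariant map $Y\to(S^1)^q$. Let $\widehat Y$ be the pullback of the universal cover. The actions of $\Gamma$ and of the deck group $\Z^q=\langle s_1,\dots,s_q\rangle$ on $\widehat Y$ commute, and $\Gamma$ fixes the vertices. The map to $BG$ lifts to a map $\widehat Y_{h\Gamma}\to BN$ which intertwines $s_\alpha$ with $t_\alpha$. At the base vertex it induces the inclusion of $\Gamma$. It therefore suffices to show that $\theta=\prod_\alpha(s_\alpha-1)$ kills the class $z\in H_k^\Gamma(\widehat Y)$ placed at the base vertex.

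Order the vertices of each simplex of $X$ by their labels. Let $D_*$ be the augmented simplicial chain complex of $X$, graded by the number of vertices, so that $D_0=\Z\cdot\varnothing$. The cellular chains of $\widehat Y$ are $\Z[\Z^q]\otimes D_*$, with
\[ \partial(v_0,\dots,v_p)=\sum_i(-1)^i(s_{\ell(v_i)}-1)(v_0,\dots,\widehat{v_i},\dots,v_p). \]
Hence
\[ \sigma\longmapsto\prod_{\alpha\notin\ell(\sigma)}(s_\alpha-1)\cdot\sigma \]
is a $\Gamma$--equivariant chain map $D_*\to C_*(\widehat Y)$ sending $\varnothing$ to $\theta$ times the base vertex. So $\theta z$ is the image of $z$ under
\[ H_k(\Gamma)\longrightarrow H_k(\Gamma;D_*)\longrightarrow H_k^\Gamma(\widehat Y). \]
Since $D_*$ is the cone of the augmentation $C_*(X)\to\Z$, the first arrow kills every class carried by $X$.
\end{proof}

\subsection{Free groups}\label{subfree}

Fix $m\ge2$ and $z\in H_k(\IA_m)$. Let $f_1,f_2,\dots$ be the free generators, let $e_1,e_2,\dots$ be their homology classes, and put $A=\Z^m$ and $A^*=\Hom(A,\Z)$. For $j>m$, $\psi\in A^*$, and $a\in A$, define two matrices by
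\[ x(\psi,j)\colon e_i\mapsto e_i+\psi(e_i)e_j\quad(i\le m),\qquad\qquad y(a,j)\colon e_j\mapsto e_j+a, \]
each fixing the remaining basis vectors.

\begin{proposition}\label{rely}
For $a_1,\dots,a_{k+1}\in A$ we have $\prod_{i=1}^{k+1}\big(y(a_i,m+i)-1\big)z=0$ in $H_k(\IA_{m+k+1})$.
\end{proposition}

\begin{proof}
Let $X_i$ be the set of elements of $F_m$ with homology class $a_i$. The group $\IA_m$ acts on the join $X_1*\cdots*X_{k+1}$, which is $(k-1)$--connected. Give $w\in X_i$ the label $i$, and let $\tau(w)$ send $f_{m+i}$ to $f_{m+i}w$ and fix the other generators. This is a commuting family, so Lemma \ref{commuting} applies.
\end{proof}

The matrices $x(\psi,j)$ take more work. We use the spine of Auter space \cite{CV,HV}. Its vertices $v$ are the marked based graphs $\Theta_v$ of rank $m$, and its simplices are the chains of forest collapses. The spine is contractible. The group $\Aut(F_m)$ acts on it by changing the markings, with finite stabilizers, so the torsion-free group $\IA_m$ acts freely.

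\begin{proposition}\label{relx}
Let $\Lambda_1,\dots,\Lambda_{2k+1}$ be proper subgroups of $A^*$. There are finitely many pairs $(\psi_\alpha,i_\alpha)$, with $1\le i_\alpha\le 2k+1$ and $\psi_\alpha\in A^*\smallsetminus\Lambda_{i_\alpha}$, that have the following property. If the integers $m<j_\alpha\le n$ satisfy $j_\alpha\ne j_\beta$ whenever $i_\alpha\ne i_\beta$, then
\[ \prod_\alpha\big(x(\psi_\alpha,j_\alpha)-1\big)z=0\quad\text{in }H_k(\IA_n). \]
\end{proposition}

\begin{proof}
Let $K$ be the $k$--skeleton of the spine, which carries $z$. A point $s\in K$ with barycentric coordinates $(s_v)$ determines a marked metric graph $\Theta_s$: the length of an edge is the sum of the $s_v$ over those $\Theta_v$ in which it survives. The universal cover $\widetilde\Theta_s$ is a tree with a base vertex $p_0$. If $s_v>0$, then each edge of $\widetilde\Theta_v$ is an edge of $\widetilde\Theta_s$. We call $1,\dots,2k+1$ \emph{colors}.

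\emph{Step 1: a moving point of each color.}
Counting signed crossings of an oriented edge of $\Theta_v$ defines an element of $A^*$, the \emph{class} of that edge and of its lifts. These classes generate $A^*$. So for each $v$ and $i$ we may choose an oriented edge $\epsilon_{v,i}$ of $\widetilde\Theta_v$ whose class is not in $\Lambda_i$. Since $\IA_m$ acts freely and preserves classes, we can make these choices equivariantly.

Choose disjoint intervals $J_i=[\lambda_i-\delta,\lambda_i+\delta]\subset(0,\frac1{k+1})$, one for each color, and put
\[ \rho_i(s)=\min\Big(1,\ \delta^{-1}\min_v|s_v-\lambda_i|\Big). \]
If $\rho_i(s)=0$, set $p_i(s)=p_0$. Otherwise let $v$ be the most collapsed vertex with $s_v>\lambda_i$. It exists because some coordinate is at least $\frac1{k+1}$, and it is locally constant on $\{\rho_i>0\}$. The \emph{station} of color $i$ is the point at fraction $i/(4k+4)$ of the way along $\epsilon_{v,i}$ in $\widetilde\Theta_s$. Let $p_i(s)$ be the point at fraction $\rho_i(s)$ of the way along the geodesic from $p_0$ to the station. Then $p_i$ is continuous and equivariant. Write $\bar p_i(s)$ for its image in $\Theta_s$.

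\emph{Step 2: a cover of $K$.}
Call $i$ \emph{parked} at $s$ if no coordinate of $s$ lies in $J_i$. In that case $p_i(s)$ is at its station. Call $i$ \emph{active} if it is parked and $\bar p_i(s)\ne\bar p_j(s)$ for all colors $j\ne i$.

At most $k$ coordinates of $s$ lie in $(0,\frac1{k+1})$, so at most $k$ colors are not parked; this is the covering device of Ostrand \cite{Os}. The fractions $i/(4k+4)$ are distinct and less than $\frac12$, so parked colors occupy distinct points of $\Theta_s$. Each unparked color therefore coincides with at most one parked color. As there are $2k+1$ colors, some color is active.

Thus the invariant open sets $O_i=\{s\mid i\text{ is active at }s\}$ cover $K$. Form the nerve of the cover by all components of all the $O_i$. Adjacent vertices of the nerve have different colors. An invariant partition of unity maps $K$ equivariantly to the nerve, so $z$ is carried by the full subcomplex $X$ on finitely many vertex orbits $\alpha$. We use these orbits as labels. Let $i_\alpha$ be the color of $\alpha$. Let $\psi_\alpha\notin\Lambda_{i_\alpha}$ be the class of the edge that contains the station over the components in $\alpha$.

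\emph{Step 3: the commuting family.}
Let the $j_\alpha$ be given. For each $j$ with $m<j\le n$, attach a loop to $\Theta_s$. Attach it at $\bar p_{i_\alpha}(s)$ if $j=j_\alpha$, which is unambiguous by hypothesis, and at the base vertex if $j$ is none of the $j_\alpha$. The marking and the geodesics $[p_0,p_i(s)]$ identify the fundamental group of the enlarged graph with $F_n$, with the $j$th loop representing $f_j$.

Let $c$ be a component in the orbit $\alpha$, let $i=i_\alpha$, and let $s\in c$. Take a segment that starts at $\bar p_i(s)$, runs in the positive direction, and is short enough to miss the vertices and the other marked points. Define a self-map of the enlarged graph which sends this segment once around the loop $j_\alpha$ and then along itself, and which is the identity elsewhere. It is a based homotopy equivalence, with inverse given by the reversed loop. The induced automorphism of $F_n$ lifts $x(\psi_\alpha,j_\alpha)$.

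This automorphism is determined by the signed sequences of lifts of the segment that are crossed by the geodesics from $p_0$ to the points $f_lp_0$ with $l\le m$ and to the points $p_1(s),\dots,p_{2k+1}(s)$. While $i$ is active, $\bar p_i$ meets no vertex and no other marked point, so these sequences are locally constant in $s$. The automorphism therefore depends only on $c$, and we call it $\tau(c)$.

Changing the marking by $\gamma\in\IA_m$ conjugates $\tau(c)$ by $\gamma$. If $c$ and $c'$ are adjacent, compute both automorphisms at a point of $c\cap c'$. The two self-maps are supported on disjoint segments and fix all the attached loops, so they commute. Now apply Lemma \ref{commuting}.
\end{proof}

\subsection{Surfaces}\label{subsurf}

Let $a_1,b_1,a_2,b_2,\dots$ be the standard symplectic basis, with $\langle a_i,b_i\rangle=1$. For vectors $u,w$ with $\langle u,w\rangle=0$, put
\[ t_u(h)=h+\langle u,h\rangle u,\qquad E_{u,w}(h)=h+\langle u,h\rangle w+\langle w,h\rangle u. \]
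We choose the handedness of Dehn twists so that the twist $T_c$ about a curve $c$ acts by $t_{[c]}$. For vectors in a common isotropic subgroup, these matrices commute, $E_{u,w}$ is additive in each variable, and
\begin{equation}\label{polar}
t_{u+w}=t_ut_wE_{u,w}.
\end{equation}

Fix $m\ge2$ and $z\in H_k(\cI_m)$. Put $\Sigma=\Sigma_{m,1}$ and $A=H_1(\Sigma)\cong H_1(\Sigma,\partial\Sigma)$. For a proper subgroup $\Lambda<A$, define a simplicial complex $\mathcal A_\Lambda$ as follows. A vertex is an isotopy class, relative to endpoints, of properly embedded arcs whose homology class is not in $\Lambda$. The two endpoints may be any distinct points of $\partial\Sigma$. Vertices span a simplex if they have disjoint representatives, endpoints included. The following lemma is an instance of Hatcher's surgery argument \cite{Ha}.

\begin{lemma}\label{arcs}
The complex $\mathcal A_\Lambda$ is contractible.
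\end{lemma}

\begin{proof}
Take a finite subcomplex. Represent its vertices by geodesics for a hyperbolic metric with geodesic boundary, so that adjacent vertices are represented by disjoint arcs. Embedded arcs generate $A$, so there is an arc $\omega$ whose class is not in $\Lambda$. Put $\omega$ in general position with respect to the collection.

Let $\omega_0$ be the initial segment of $\omega$ up to its first intersection with an arc $\beta$ of the collection. The frontier of a thin neighborhood of $\beta\cup\omega_0$ contains two arcs that run along $\omega_0$. Their classes, suitably oriented, add up to $[\beta]$. So one of them, say $\beta'$, has class outside $\Lambda$. The arc $\beta'$ misses $\beta$ and every arc of the collection that misses $\beta$. Replacing $\beta$ by $\beta'$ therefore changes our map into $\mathcal A_\Lambda$ by a homotopy. It also lowers the number of intersections with $\omega$. After finitely many steps the image lies in the star of $\omega$.
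\end{proof}

\begin{proposition}\label{relsurf}
For each proper subgroup $\Lambda<A$ there are $\psi_1,\dots,\psi_q\in A\smallsetminus\Lambda$ such that, for large $n$,
\[ (E_{\psi_1,b_{m+1}}-1)\cdots(E_{\psi_q,b_{m+q}}-1)\,z=0\quad\text{in }H_k(\cI_n). \]
\end{proposition}

\begin{proof}
By Lemma \ref{arcs}, the class $z$ is carried by the full subcomplex $X\subset\mathcal A_\Lambda$ on finitely many $\cI_m$--orbits $\alpha=1,\dots,q$. We use these as labels. The arcs in an orbit $\alpha$ share their endpoints, so adjacent vertices have different labels. Once oriented alike, the arcs in $\alpha$ also share a class $\psi_\alpha\notin\Lambda$. Call two orbits \emph{adjacent} if they contain adjacent vertices.

Attach a collar to $\partial\Sigma$. Join the two endpoints belonging to $\alpha$ by an embedded arc $\delta_\alpha$ in the collar, with these arcs in general position. For $v\in\alpha$, the union $v\cup\delta_\alpha$ is a simple closed curve whose homology class $c_\alpha$ does not depend on $v$. We now add handles to the collar in three stages, keeping the surface oriented and retaining the notation.
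\begin{enumerate}
\item Remove each crossing between the $\delta_\alpha$ by leading one strand over a new handle. If $\alpha$ and $\beta$ are adjacent, then $\delta_\alpha\cap\delta_\beta=\varnothing$, and hence $\langle c_\alpha,c_\beta\rangle=0$.
\item Suppose that $\langle c_\alpha,c_\beta\rangle\ne0$, so that $\alpha$ and $\beta$ are not adjacent. Take a torus with two curves that cross once, and join it to the collar by two tubes, one beside $\delta_\alpha$ and one beside $\delta_\beta$. Through these tubes, band-sum $\delta_\alpha$ with the first curve and $\delta_\beta$ with the second. This changes $\langle c_\alpha,c_\beta\rangle$ by $\pm1$, with either sign available, and creates no other crossing. Repeat until the $c_\alpha$ are pairwise orthogonal.
\item Beside each $\delta_\alpha$, take the connected sum with one more torus. Let $\delta'_\alpha$ be the band sum of $\delta_\alpha$ with a nonseparating curve in this torus.
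\end{enumerate}
The resulting surface can be identified with $\Sigma_{n,1}$, containing $\Sigma$ in the standard way. Its first homology is an orthogonal sum $A\oplus V$. We choose the identification so that the curves added in (3) have classes $b_{m+\alpha}$. Then $c_\alpha=\psi_\alpha+\eta_\alpha$ with $\eta_\alpha\in V$, and all the $c_\alpha$ and $b_{m+\alpha}$ together span an isotropic subgroup.

For $v\in\alpha$ put $\tau(v)=T_{v\cup\delta'_\alpha}T_{v\cup\delta_\alpha}^{-1}$. This is equivariant. If $v$ and $w$ are adjacent, then the curves used for $v$ are disjoint from those used for $w$. By \eqref{polar}, we have a commuting family over the pairwise commuting matrices
\[ t_{c_\alpha+b_{m+\alpha}}t_{c_\alpha}^{-1}=E_{\psi_\alpha,b_{m+\alpha}}\,g_\alpha,
\qquad g_\alpha=E_{\eta_\alpha,b_{m+\alpha}}\,t_{b_{m+\alpha}}. \]
Each $g_\alpha$ lies in $\Sp(V)$ and so fixes $z$. It also commutes with every $E_{\psi_\beta,b_{m+\beta}}$, because $\eta_\alpha$ and $b_{m+\alpha}$ are orthogonal to $\psi_\beta$ and $b_{m+\beta}$. The $g_\alpha$ may therefore be deleted from the relation given by Lemma \ref{commuting}.
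\end{proof}

\section{Modules over $\VIC(\Z)$ and $\SI(\Z)$}\label{secmod}

Section \ref{subprelim} records what we need about central stability homology. Section \ref{subnil} turns relations like those of Section \ref{secrel} into nilpotence. Section \ref{subcrit} turns nilpotence into finite generation over $\FI$.

\subsection{Preliminaries}\label{subprelim}

The \emph{central stability homology} $\widetilde H_p(M)_n$, for $p\ge-1$, is the homology of a chain complex that depends exactly on the $Q_\bullet$--module $M$ \cite[Definition 3.14]{MPW}. The group $\widetilde H_{-1}(M)_n$ vanishes if and only if the image of $M_{n-1}$ generates $M_n$ over $Q_n$. When this holds for all large $n$, we say that $M$ is \emph{generated in finite degree}. The module $M$ is centrally stable if and only if $\widetilde H_{-1}(M)_n$ and $\widetilde H_0(M)_n$ vanish for large $n$ \cite[Remark 3.16]{MPW}.

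\begin{proposition}[Miller--Patzt--Wilson]\label{finitecentral}
If $M$ is eventually finite, then it has finite polynomial degree in large ranks. Moreover, for each $p$ we have $\widetilde H_p(M)_n=0$ for all large $n$.
\end{proposition}

\begin{proof}
Finitely generated $\FI$--modules over $\Z$ are Noetherian \cite[Theorem A]{CEFN}, and hence finitely presented. So they have finite polynomial degree in large ranks \cite[Theorem 3.30]{MPW}. This property depends only on the underlying $\FI$--module in large ranks. It implies the vanishing by \cite[Corollaries 3.33 and 3.36]{MPW}.
\end{proof}

Write $Q_\infty=\bigcup_nQ_n$ and $M_\infty=\varinjlim M_n$. We define subgroups $U_i^\pm\le Q_\infty$ by listing their \emph{standard generators}.
\begin{itemize}
\item In the general linear case, $U_i^+$ is generated by the elementary matrices $e_{ij}$ and $U_i^-$ by the $e_{ji}$, for $j\ne i$. These groups are abelian.
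\item In the symplectic case, let $u=a_i$ for $U_i^+$ and $u=b_i$ for $U_i^-$. The generators are $t_u$ and the $E_{u,w}$ with $w\in\{a_j,b_j\mid j\ne i\}$. Here $t_u$ is central and $E_{u,w}E_{u,w'}=E_{u,w+w'}t_u^{\langle w,w'\rangle}$.
\end{itemize}
Let $U_i^\pm(n)\le Q_n$ be the subgroup generated by the standard generators whose indices are at most $n$. The next lemma is the usual stable rank reduction.

\begin{lemma}\label{factor}
For $n\ge d+2$,
\[ Q_n=\Big(\prod_{i=1}^dU_i^-(n)\,U_i^+(n)\,U_i^-(n)\,U_i^+(n)\Big)\cdot(1\times Q_{n-d}). \]
\end{lemma}

\begin{proof}
By induction it suffices to treat $d=1$ and $n\ge3$. The stabilizer of the first basis vector is $U_1^+(n)(1\times Q_{n-1})$. So we must move any primitive vector to the first basis vector by applying elements of $U_1^-(n)$, $U_1^+(n)$, and $U_1^-(n)$ in turn. Write the vector as $(r,v)$, where $r$ is its first coordinate. Since $\Z$ has stable rank $2$, some vector in $v+r\Z^{\dim v}$ is primitive.

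In the general linear case, $U_1^-(n)$ adds arbitrary multiples of $r$ to the entries of $v$, so we can make $v$ primitive. Then $U_1^+(n)$ makes $r=1$, and $U_1^-(n)$ makes $v=0$.

In the symplectic case write $v=(r',v')$, where $r'$ is the coefficient of $b_1$. The element $t_{b_1}^cE_{b_1,w}$ fixes $r$ and replaces $v$ by
\[ \big(r'-cr+\langle w,v'-rw\rangle,\ v'-rw\big). \]
This is primitive if and only if $(r'-cr,\,v'-rw)$ is, so we can again make $v$ primitive. Next, $t_{a_1}^cE_{a_1,w}$ adds $cr'+\langle w,v'\rangle$ to $r$, so we can make $r=1$. The displayed formula then lets us make $v=0$.
\end{proof}

\subsection{Nilpotent actions}\label{subnil}

Let $I(U)$ be the augmentation ideal of a group $U$, and let $z$ be an element of a $\Z[U]$--module. We say that $U$ is \emph{nilpotent on $z$} if $I(U)^rz=0$ for some $r$. An element $g$ is \emph{unipotent on $z$} if $(g-1)^rz=0$ for some $r$.

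\begin{lemma}\label{normal}
If $U$ is generated by finitely many normal subgroups that are nilpotent on $z$, then $U$ is nilpotent on $z$.
\end{lemma}

\begin{proof}
Call the subgroups $U_1,\dots,U_s$, and suppose that $I(U_l)^rz=0$ for each $l$. The ideals $J_l=\Z[U]I(U_l)$ are two-sided, their sum is $I(U)$, and $J_l^r=\Z[U]I(U_l)^r$. Hence $I(U)^{rs}\subseteq\sum_lJ_l^r$ kills $z$.
\end{proof}

The following lemma is modeled on the classical fact, going back to Fr\'echet \cite{Fr}, that functions killed by iterated differences are polynomials.

\begin{lemma}\label{frechet}
Let $P$ be a finitely generated abelian group, and let $B$ be free abelian on $b_1,b_2,\dots$. Let $J\subseteq\Z[P\otimes B]$ be an ideal invariant under the action of $\GL_\infty(\Z)$ on $B$. Suppose that for each proper subgroup $\Lambda<P$ there are $\psi_1,\dots,\psi_q\notin\Lambda$ with
\[ \prod_{\alpha=1}^q\big([\psi_\alpha\otimes b_\alpha]-1\big)\in J. \]
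Then $J$ contains a power of $I=I(P\otimes B)$.
\end{lemma}

\begin{proof}
For $\Lambda\le P$, let $I_\Lambda$ be the ideal generated by the elements $[\psi\otimes c]-1$ with $\psi\in\Lambda$ and $c\in B$. Then $I_{\Lambda+\Lambda'}=I_\Lambda+I_{\Lambda'}$ and $I_P=I$.

We first show that the displayed relation implies $\prod_\alpha I_{\Z\psi_\alpha}\subseteq J$. Given $c_1,\dots,c_q\in B$, choose distinct basis vectors $d_1,\dots,d_q$ that occur in none of them. The element $[\psi_\alpha\otimes c_\alpha]-1$ lies in the ideal generated by
\[ [\psi_\alpha\otimes d_\alpha]-1\qquad\text{and}\qquad[\psi_\alpha\otimes(c_\alpha+d_\alpha)]-1. \]
Every tuple whose $\alpha$th entry is $d_\alpha$ or $c_\alpha+d_\alpha$ lies in the orbit of $(b_1,\dots,b_q)$. Expanding the product gives $\prod_\alpha([\psi_\alpha\otimes c_\alpha]-1)\in J$, as required.

If the lemma fails, choose $\Lambda$ maximal such that $J+I_\Lambda$ contains no power of $I$. It is a proper subgroup, so the hypothesis provides elements $\psi_\alpha\notin\Lambda$. By maximality, $I^{r_\alpha}\subseteq J+I_\Lambda+I_{\Z\psi_\alpha}$ for some $r_\alpha$. Multiplying these inclusions gives $I^{\sum r_\alpha}\subseteq J+I_\Lambda$, a contradiction.
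\end{proof}

Every matrix in the relations of Section \ref{secrel} involves a coordinate added by stabilization. The next lemma reaches the transvections inside $Q_m$.

\begin{lemma}\label{heis}
Let $z$ be an element of a $\Z[Q_{m+1}]$--module.
\begin{enumerate}
\item In the general linear case, let $i,j\le m$ be distinct. If $e_{i,m+1}$ and $e_{m+1,j}$ are unipotent on $z$, then so is $e_{ij}$.
\item In the symplectic case, let $u\in\Z^{2m}$, $a=a_{m+1}$, and $b=b_{m+1}$. If $E_{u,a}$, $E_{u,b}$, and $t_b$ are unipotent on $z$, then so is $t_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) put $(x,y,t)=(e_{i,m+1},e_{m+1,j},e_{ij})$ and $C=\langle y,t\rangle$. In case (2) put $(x,y,t)=(E_{u,a},t_b,t_u)$ and $C=\langle y,t,E_{u,b}\rangle$. Then $C$ is abelian and normalized by $x$. In the two cases we have, respectively,
\begin{equation}\label{conj}
x^hyx^{-h}=y\,t^h\qquad\text{and}\qquad x^hyx^{-h}=t_{b+hu}=y\,E_{u,b}^h\,t^{h^2}.
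\end{equation}
The ring $R=\Z[C]$ is a finitely generated commutative ring, so it is Noetherian and Jacobson and has finite residue fields. It suffices to show that $t-1$ lies in every maximal ideal $\fm\supseteq\Ann_R(z)$. Let $p$ be the characteristic of $R/\fm$.

Choose $r$ with $(x-1)^rz=(y-1)^rz=0$. The $R$--module $W=\sum_hRx^hz$ is finitely generated, and $z\ne0$ in $W_\fm$. By the Krull intersection theorem, $z\notin p^eW_\fm$ for some $e$. If $h$ is a large enough power of $p$, then
\[ x^hz-z=\sum_{0<l<r}\binom hl(x-1)^lz\in p^eW, \]
so $x^hz\ne0$ in $W_\fm$. Since $(x^hyx^{-h}-1)^r$ kills $x^hz$, we get $x^hyx^{-h}\equiv1\pmod\fm$. By hypothesis $y\equiv1$, and also $E_{u,b}\equiv1$ in case (2). So by \eqref{conj} the image of $t$ in the field $R/\fm$ has $p$--power order, and it must be $1$.
\end{proof}

\subsection{A criterion for finite generation over $\FI$}\label{subcrit}

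\begin{definition}
A $\Z[Q_\infty]$--module is \emph{locally nilpotent} if each $U_i^\pm$ is nilpotent on each of its elements.
\end{definition}

We will use two standard facts about modules of type $FP_\infty$. First, if two terms of a short exact sequence have this property, then so does the third. Second, a $\Z[Q_n]$--module that is finitely generated over $\Z$ has this property, because the group $Q_n$ is of type $FP_\infty$ \cite{BS}.

\begin{theorem}\label{criterion}
Let $M$ be a $Q_\bullet$--module that is generated in finite degree. Suppose that $M_n$ is finitely generated over $\Z[Q_n]$ for all large $n$, and that $M_\infty$ is locally nilpotent. Then $M$ is eventually finite.
\end{theorem}

\begin{proof}
Let $\overline M_n$ be the image of $M_n$ in $M_\infty$, so that there is an exact sequence of $Q_\bullet$--modules
\[ 0\longrightarrow M'\longrightarrow M\longrightarrow\overline M\longrightarrow0. \]

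We claim that for each finitely generated $\FI$--submodule $L\subseteq\overline M$ there is a finitely generated $\FI$--submodule $L^+\subseteq\overline M$ with $U_i^\pm(n)L_n\subseteq L^+_n$ for all $i\le n$. We may assume that $L$ is generated by one element $z\in\overline M_m$. Choose $r\ge1$ with $I(U_i^\pm)^rz=0$ for all $i\le m+1$. Let $L^+$ be generated by the elements $wz\in\overline M_{n'}$, where $m\le n'\le m+r$ and $w$ is a product of fewer than $r$ standard generators lying in $Q_{n'}$. There are finitely many of these.

The group $L_n$ is spanned by the elements $\pi z$ for permutations $\pi$, and $U_i^\pm(n)\pi z=\pi U^\pm_{\pi^{-1}(i)}(n)z$. Permutations of the indices greater than $m$ fix $z$. So it suffices to show that $U_i^\pm(n)z\subseteq L_n^+$ for $i\le m+1$. Modulo the $r$th power of its augmentation ideal, $\Z[U_i^\pm(n)]$ is spanned by products $w$ of fewer than $r$ standard generators. Such a product involves at most $r$ indices greater than $m$. After a permutation of those indices, $wz$ is the image of a generator of $L^+$. This proves the claim.

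Choose $d$ so that finitely many elements of $M_d$ generate $M_n$ over $Q_n$ for every $n\ge d$. They are fixed by $1\times Q_{n-d}$. Start with the $\FI$--submodule of $\overline M$ that they generate, and apply the claim $4d$ times. By Lemma \ref{factor}, the resulting finitely generated $\FI$--module equals $\overline M$ in ranks $n\ge d+2$. So $\overline M$ is eventually finite.

It remains to show that $M'_n=0$ for large $n$. Proposition \ref{finitecentral} and the exact sequence
\[ \widetilde H_0(\overline M)_n\longrightarrow\widetilde H_{-1}(M')_n\longrightarrow\widetilde H_{-1}(M)_n \]
show that $M'$ is generated in finite degree. For large $e$, the group $\overline M_e$ is finitely generated over $\Z$, and hence finitely presented over $\Z[Q_e]$. Thus $M'_e$ is finitely generated over $\Z[Q_e]$. So finitely many elements of a single $M'_e$ generate all later $M'_n$. Each of them dies after finitely many stabilizations.
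\end{proof}

\section{Applications}\label{secapp}

We now return to the Torelli groups. Let $1\to N_n\to G_n\to Q_n\to1$ be the sequence defining either $N_n=\IA_n$ or $N_n=\cI_n$. Write $H_k(N)$ for the $Q_\bullet$--module $n\mapsto H_k(N_n)$.

\subsection{Local nilpotence}

\begin{theorem}\label{locnil}
For every $k$, the module $H_k(N)_\infty$ is locally nilpotent.
\end{theorem}

\begin{proof}
Fix $z$ and $i$, and choose $m\ge\max(i,2)$ such that $z$ comes from $H_k(N_m)$. Then $z$ is fixed by every matrix supported on the indices greater than $m$.

Suppose first that $N=\IA$. The matrices $x(\psi,j)$ generate a group $A^*\otimes B$, and the matrices $y(a,j)$ generate a group $A\otimes B$, where $B$ has a basis indexed by $j>m$. In both cases, conjugation by matrices that fix $z$ realizes the action of $\GL_\infty(\Z)$ on $B$. So the annihilator of $z$ in either group ring is invariant. It satisfies the hypothesis of Lemma \ref{frechet}. For the first group, use Proposition \ref{relx} with every $\Lambda_i$ equal to $\Lambda$ and with distinct $j_\alpha$. For the second, use Proposition \ref{rely}.

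Both groups are therefore nilpotent on $z$. By Lemma \ref{heis}, every elementary matrix in $\GL_m(\Z)$ is unipotent on $z$. The abelian group $U_i^\pm$ is generated by finitely many of these matrices together with a subgroup of one of the two groups above. Lemma \ref{normal} finishes this case.

Now suppose that $N=\cI$. Let $B$ be spanned by the $b_j$ with $j>m$, and put
\[ U=\{g\in Q_\infty\mid g|_B=\mathrm{id},\ (g-1)A\subseteq B\}. \]
The homomorphism $U\to\Hom(A,B)\cong A\otimes B$ given by $g\mapsto(g-1)|_A$ sends $E_{\psi,b}$ to $\psi\otimes b$. Its kernel fixes $A$ pointwise, and hence fixes $z$. Being normal, the kernel acts trivially on $\Z[U]z$, which is therefore a module over $\Z[A\otimes B]$. The annihilator of $z$ is again invariant under $\GL_\infty(\Z)$. By Proposition \ref{relsurf} and Lemma \ref{frechet}, the group $U$ is nilpotent on $z$. By symmetry the same holds with the $a_j$ in place of the $b_j$. Since $t_{b_{m+1}}$ fixes $z$, Lemma \ref{heis} shows that $t_u$ is unipotent on $z$ for every $u\in A$.

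Let $u$ be $a_i$ or $b_i$. The corresponding group $U_i^\pm$ is generated by the abelian normal subgroups
\[ \langle t_u,E_{u,b_j}\mid j>m\rangle,\qquad\langle t_u,E_{u,a_j}\mid j>m\rangle,\qquad\langle t_u,E_{u,w}\rangle, \]
where $w$ runs over the $a_j$ and $b_j$ with $i\ne j\le m$. By \eqref{polar}, a subgroup of the last kind lies in the abelian group $\langle t_u,t_w,t_{u+w}\rangle$. Lemma \ref{normal} shows that each of these subgroups is nilpotent on $z$, and then that $U_i^\pm$ is.
\end{proof}

\subsection{$H_k(\IA_n)$ and $H_k(\cI_g)$}

The next lemma supplies the second hypothesis of Theorem \ref{criterion}.

\begin{lemma}\label{FP}
Fix $n$. If $H_q(N_n)$ is finitely generated over $\Z$ for all $q<k$, then $H_k(N_n)$ is finitely generated over $\Z[Q_n]$.
\end{lemma}

\begin{proof}
The group $G_n$ is of type $FP_\infty$ \cite{CV,Har}. So $H_*(N_n)$ is the homology of a complex $C_*$ of finitely generated free $\Z[Q_n]$--modules. Its cycles and boundaries fit into exact sequences
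\[ 0\to B_q\to Z_q\to H_q(N_n)\to0,\qquad0\to Z_{q+1}\to C_{q+1}\to B_q\to0. \]
Starting from $Z_0=C_0$, we find inductively that $Z_q$ is of type $FP_\infty$ for $q\le k$.
\end{proof}

We prove Theorems \ref{thmA} and \ref{thmB} in the following expanded form.

\begin{ThmAB}
For every $k$, the modules $H_k(\IA)$ and $H_k(\cI)$ are eventually finite. They have finite polynomial degree in large ranks, and each of their central stability homology groups vanishes in large ranks. For every field $\mathbb F$, the dimension of $H_k(N_n;\mathbb F)$ is eventually a polynomial in $n$. A single positive integer annihilates the torsion of $H_k(N_n)$ for all large $n$.
\end{ThmAB}

\begin{proof}
We prove eventual finiteness by induction on $k$, the case $k=0$ being clear. We use the spectral sequence of Putman--Sam \cite{PS}, in the form given in \cite[Propositions 3.20 and 3.39]{MPW}. It has
\[ E^2_{p,q}=\widetilde H_p(H_q(N))_n\qquad(p\ge-1,\ q\ge0) \]
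and converges to zero for $p+q\le(n-3)/2$. From the second page on, no nonzero differential leaves the positions $(-1,k)$ and $(0,k)$. Those that arrive come from finitely many positions with $q<k$. By induction and Proposition \ref{finitecentral}, the groups in those positions vanish for large $n$. Hence $H_k(N)$ is centrally stable, and in particular it is generated in finite degree.

By induction, $H_q(N_n)$ is finitely generated over $\Z$ for $q<k$ and large $n$. Lemma \ref{FP} and Theorem \ref{locnil} now verify the remaining hypotheses of Theorem \ref{criterion}. So $H_k(N)$ is eventually finite, which completes the induction.

The second assertion is Proposition \ref{finitecentral}. By Noetherianity, the torsion submodule of $H_k(N)$ is eventually finite, which gives the last assertion. By Noetherianity and the universal coefficient theorem, $H_k(N;\mathbb F)$ is finitely generated in large ranks as an $\FI$--module over $\mathbb F$. Its dimension is then eventually polynomial by \cite[Theorem B]{CEFN}.
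\end{proof}

\subsection{A range for finite generation of $H_k(\IA_n)$}

For Theorem \ref{thmC} we must keep track of the number of stabilizations.

\begin{lemma}\label{finitelevel}
Let $m\ge2$, $z\in H_k(\IA_m)$, and $n\ge m+2k+1$. Then every elementary matrix in $\GL_m(\Z)$ is unipotent on $z\in H_k(\IA_n)$.
\end{lemma}

\begin{proof}
We may assume that $n=m+2k+1$. Let $L=P\otimes\Z^{2k+1}$ be the subgroup of $\GL_n(\Z)$ generated by the $x(\psi,j)$, with $P=A^*$, or by the $y(a,j)$, with $P=A$. By Lemma \ref{heis} it suffices to show that $L$ is nilpotent on $z$. Since $\Z[L]$ is Noetherian and Jacobson, we need only show that every character $\chi$ of $L$ with values in a field that kills $\Ann(z)$ is trivial.

Let $\chi_1,\dots,\chi_{2k+1}$ be the components of $\chi$, and suppose that one of them, say $\chi_1$, is nontrivial. The ideal $\Ann(z)$ is invariant under $\GL_{2k+1}(\Z)$. So we may multiply each trivial component by $\chi_1$ and assume that all components are nontrivial. Apply Proposition \ref{relx} with $\Lambda_i=\ker\chi_i$ and $j_\alpha=m+i_\alpha$, or Proposition \ref{rely} with $a_i\notin\ker\chi_i$. We obtain an element of $\Ann(z)$ on which $\chi$ is nonzero, a contradiction.
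\end{proof}

Fix a conjugate $t$ of $e_{12}$ in $\GL_n(\Z)$. It has the form $t(h)=h+\varphi(h)v$, with $v$ and $\varphi$ primitive and $\varphi(v)=0$, and all matrices of this form are conjugate. A splitting $F_n=C*C'$ is \emph{adapted} if $v\in H_1(C)$ and $\varphi$ vanishes on $H_1(C')$. Then $t$ is the identity on $H_1(C')$ and is conjugate to $e_{12}$ on $H_1(C)$. We use the following observation.
\begin{itemize}
\item[$(*)$] Let $D$ be free of finite rank at least $2$, let $v'\in H_1(D)$, and let $\varphi'\in H^1(D)$. There is a splitting $D=D_1*D_2$ with $D_1$ of rank $2$, $v'\in H_1(D_1)$, and $\varphi'|_{D_2}=0$.
\end{itemize}
To see this, choose a basis of $H_1(D)$ in which $\varphi'$ is a multiple of the first coordinate. Change the other basis vectors so that $v'$ lies in the span of the first two, and lift the basis to $D$.

Let $H_k(\IA_n)_t$ be the localization of the $\Z[t^{\pm1}]$--module $H_k(\IA_n)$ obtained by inverting $t-1$. It vanishes exactly when $t$ is unipotent on every element. In the next proof we find a suitable generator inside each block of three. This follows an idea that Putman used for partial Torelli groups \cite{PuPT}.

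\begin{lemma}\label{reduce}
Let $n\ge7k+3$. Suppose that for each $q<k$, elementary matrices are unipotent on every element of $H_q(\IA_{n-1-k+q})$. Then $H_k(\IA_n)_t$ is the sum of the images of the modules $H_k(\IA(C))_t$, taken over the adapted splittings $F_n=C*\langle u\rangle$.
\end{lemma}

\begin{proof}
Let $X$ be the complex with a $p$--simplex for each pair $(\{u_0,\dots,u_p\},C)$ such that $F_n=C*\langle u_0\rangle*\cdots*\langle u_p\rangle$ is adapted with first factor $C$. Faces are formed by moving some of the $u_i$ into $C$. We first show that $X$ carries every class in $H_k(\IA_n)$.

Let $\mathcal M(s)$ be the complex whose simplices are the collections of disjoint triples in a set of size $s$. We claim that it is $(k-1)$--acyclic for $s\ge5k+3$. Fix a triple $\Delta$. Filter $\mathcal M(s)$ by the number $j$ of triples in a simplex that meet $\Delta$ without being equal to it. The bottom stage is the star of $\Delta$. For $j\ge1$, the $j$th quotient is a wedge of $j$--fold suspensions of complexes $\mathcal M(s')$ with $s'\ge s-3-2j\ge5(k-j)+3$. The claim follows by induction on $k$.

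The \emph{degree} of a based graph is $\sum(\operatorname{val}(w)-2)$, summed over the vertices $w$ other than the base vertex. By the degree theorem of Hatcher--Vogtmann \cite{HV}, the graphs of rank $n$ and degree at most $k$ span a $(k-1)$--connected subcomplex of the spine. Deleting the loops at the base vertex of such a graph $\Theta$ leaves a graph of rank at most $\sum(\operatorname{val}(w)-1)\le2k$. So $\Theta$ has at least $5k+3$ loops at its base vertex. Let $\mathcal M(\Theta)$ be the complex of disjoint triples of these loops. Such loops persist under forest collapses, so we can form the homotopy colimit $Y$ of the $\mathcal M(\Theta)$. It is a $(k-1)$--acyclic $\IA_n$--complex.

A triple of loops determines a splitting $F_n=D*D'$ together with a basis of the rank $3$ group $D$, up to order and inversion. These data are unchanged by forest collapses, and their stabilizer in $\IA_n$ fixes $D$ pointwise. By $(*)$ we can therefore choose, equivariantly in the data, a splitting $D=D_1*\langle u\rangle$ for which $(D'*D_1)*\langle u\rangle$ is adapted. Disjoint triples then give a simplex of $X$. This defines an equivariant map $Y\to X$, so $H_k^{\IA_n}(X)\to H_k(\IA_n)$ is onto.

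The preimage of $\langle t\rangle$ in $\Aut(F_n)$ acts on $X$, so $t$ acts on the spectral sequence
\[ E^1_{p,q}=\bigoplus_{\text{orbits of $p$--simplices}}H_q(\IA(C))\ \Longrightarrow\ H_{p+q}^{\IA_n}(X). \]
Each simplex is fixed by a lift of $t$ in $\Aut(C)$. So $t$ preserves each summand and acts on it through $t|_{H_1(C)}$. Since $C$ has rank $n-p-1$, inverting $t-1$ kills $E^1_{k-q,q}$ for $q<k$. Only $E^1_{0,k}$ remains in total degree $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $n_k=k^2+3k+12$. We show by induction on $k$ that $H_k(\IA_n)_t=0$ for $n\ge n_k$. The case $k=0$ is clear. For $k\ge1$ let $m=k^2+k+11$, so that
\[ m+1=n_{k-1}+2\ge7k+3\qquad\text{and}\qquad m+2k+1=n_k. \]
Since $m-k+q\ge n_q$ for $q<k$, Lemma \ref{reduce} applies in every rank greater than $m$. Applying it repeatedly, we find that $H_k(\IA_n)_t$ is generated by the images of the $H_k(\IA(C))$ for adapted splittings $F_n=C*C'$ with $C$ of rank $m$. After conjugating, we may take such a splitting to be the standard one and $t$ to be $e_{12}$. By Lemma \ref{finitelevel}, these images vanish in the localization.

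Now let $k=2$ and $n\ge13$. By Day--Putman \cite[Theorem B]{DP}, the group $H_2(\IA_n)$ is spanned by the images of the $H_2(\IA(C))$ for splittings $F_n=C*D$ with $C$ of rank $6$. Applying $(*)$ to $D$ enlarges $C$ to the first factor, of rank $8$, of an adapted splitting. Lemma \ref{finitelevel} with $m=8$ gives $H_2(\IA_n)_t=0$.

So in the stated ranges, each elementary matrix is unipotent on every element of $H_k(\IA_n)$. By Carter--Keller \cite{CK}, the group $\SL_n(\Z)$ is a product of finitely many cyclic groups generated by elementary matrices. Hence every cyclic $\Z[\GL_n(\Z)]$--submodule of $H_k(\IA_n)$ is finitely generated over $\Z$. Lemma \ref{FP} and induction on $k$ show that $H_k(\IA_n)$ is finitely generated. For $k=2$ we use here Magnus's theorem that $\IA_n$ is finitely generated for all $n$.

Finally, let $W=H_k(\IA_n;\Q)$. By Bass--Milnor--Serre \cite[Theorem 16.2]{BMS}, the action of $\SL_n(\Z)$ on $W$ agrees with an algebraic action on a subgroup of finite index. The two actions send $e_{ij}$ to unipotent matrices with a common positive power, so the actions are equal. Extend the algebraic action to an algebraic representation $W'$ of $\GL_n$. Then $W$ embeds in
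\[ \Ind_{\SL_n(\Z)}^{\GL_n(\Z)}W\cong W'\oplus(W'\otimes\det). \]
Irreducible algebraic representations of $\GL_n$ remain irreducible on $\GL_n(\Z)$, so $W$ is a sum of such representations.
\end{proof}

\end{document}
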